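\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Wt}{\mathbb W}
\newcommand{\mO}{\mathcal O}
\newcommand{\mA}{\mathcal A}
\newcommand{\mH}{\mathcal H}
\newcommand{\mK}{\mathcal K}
\newcommand{\mT}{\mathcal T}
\newcommand{\mW}{\mathcal W}
\newcommand{\B}{\mathfrak B}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\on}{\operatorname}
\newcommand{\HH}{\on{HH}}
\newcommand{\THH}{\on{THH}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Aut}{\on{Aut}}
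\newcommand{\tr}{\on{tr}}
\newcommand{\ob}{\on{ob}}

\title{Wall-Crossing Groups of Crepant Resolutions are Torsion-Free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Different stability chambers can give the same crepant resolution of $\A^3/G$ but different McKay equivalences. The differences lie in a group of autoequivalences which generalises the braid group of a Kleinian singularity. We prove that this group is torsion-free. The result holds for every crepant resolution, commutative or not, of every complex Gorenstein variety, in any dimension. We deduce a classification of the finite groups of derived symmetries of a quotient singularity, and a corresponding restriction for projective manifolds whose canonical or anticanonical class is nef and big. The proof plays the Frobenius map on topological Hochschild homology against the $F$-regularity of the singularity.
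\end{abstract}

\section{Introduction}

Let $G\subset\on{SL}_n(\C)$ be finite. For $n=2$ the Dynkin diagram of the McKay correspondence appears a second time among the symmetries of the derived category: twists along the exceptional curves of the minimal resolution generate an ADE braid group \cite{BT}. For $n=3$ the resolution is no longer unique. Each generic stability parameter $\theta$ for the McKay quiver yields a crepant resolution $\mathcal M_\theta$ of $\A^3/G$ and an equivalence
\[
\Phi_\theta\colon D^b(\mathcal M_\theta)\longrightarrow D^b_G\big(\A^3\big)
\]
\cite{BKR,CI}, and all projective crepant resolutions occur \cite{CI,Ya}. For abelian $G$, Wormleighton \cite{Wo} used Reid's recipe to compute the walls of the chamber containing the $G$-Hilbert scheme. Some of those walls flop a curve. The others leave the resolution alone and change only the equivalence.

Whenever $\mathcal M_\theta\cong\mathcal M_{\theta'}\cong Y$ over $\A^3/G$, the composite $\Phi_{\theta'}^{-1}\Phi_\theta$ is an autoequivalence of $D^b(Y)$ that does nothing away from the exceptional locus. We write $\B$ for the group of \emph{all} autoequivalences over the base with this property (Definition~\ref{def:B}). It makes sense for any crepant resolution $Y\to X$, and for noncommutative ones such as $\C[x_1,\dots,x_n]\rtimes G$. It contains the spherical twists supported on fibres and the twists by exceptional divisors. One would like to know how far it behaves like a braid group.

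The usual approach is through Bridgeland's stability manifold. This has succeeded for surface singularities of type $A$ \cite{IUU}, for $\frac13(1,1,1)$ \cite{BM} and for threefold flops \cite{HW}. A free action on a contractible manifold would force $\B$ to be torsion-free. In general, however, neither the topology of the stability manifold nor a generating set for $\B$ is known, and stability manifolds of Calabi--Yau threefolds can be disconnected \cite{No}. We prove torsion-freeness without this information.

\begin{Theorem}\label{thm:A}
Let $X$ be a normal Gorenstein complex variety. For every commutative or noncommutative crepant resolution of $X$, the group $\B$ is torsion-free.
\end{Theorem}

There is no hypothesis on the dimension, on the fibres or on projectivity. We obtain the theorem from a stronger statement, in which $|\cdot|$ denotes word length.

\begin{Theorem}[Theorem~\ref{thm:main}]\label{thm:B}
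Let $\Gamma$ be a finitely presented group and let $\gamma\in\Gamma$ satisfy $|\gamma^k|=o(k^{1/3})$ as $k\to\infty$. Then every homomorphism $\Gamma\to\B$ kills $\gamma$.
\end{Theorem}

For instance, $\B$ receives no nontrivial homomorphism from a subgroup of finite index in $\on{SL}_r(\Z)$ with $r\ge3$. For quotient singularities we can list all finite symmetry groups. Put $G^\vee=\Hom(G,\C^\times)$ and let $N$ be the normaliser of $G$ in $\on{GL}_n(\C)$.

\begin{Corollary}[Corollary~\ref{cor:quot}]
Let $G\subset\on{SL}_n(\C)$ be finite and fix no nonzero vector. Up to isomorphism, the finite subgroups of $\Aut D^b_G(\A^n)$ are exactly the finite subgroups of $G^\vee\rtimes(N/G)$.
\end{Corollary}

When $n=3$ the same holds for $D^b(\mathcal M_\theta)$. As an illustration take $G=\frac13(1,1,1)$. Bayer--Macr\`i \cite{BM} found an action of the modular group $\Gamma_1(3)$, which has elements of order $3$. One such autoequivalence is the tensor product with a character of $G$. On the smooth locus it is the tensor product with a nontrivial line bundle, so it is trivial outside a divisor but does not lie in $\B$. Theorem~\ref{thm:A} says that torsion is always visible on the smooth locus in this way.

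The theorem also applies to compact varieties. Bondal--Orlov \cite{BO} computed $\Aut D^b(Y)$ when $\pm K_Y$ is ample. Their description fails when $\pm K_Y$ is only nef and big, but its consequence for finite groups survives.

\begin{Corollary}[Corollary~\ref{cor:proj}]
Let $Y$ be a smooth projective variety with $K_Y$ or $-K_Y$ nef and big, and let $X$ be its canonical or anticanonical model. Every finite subgroup of $\Aut D^b(Y)$ embeds in $\on{Cl}(X)\rtimes\Aut(X)$.
\end{Corollary}

We outline the proof. An element $g\in\B$ is isomorphic to the identity away from a closed subset of $X$. The obstruction to extending this isomorphism takes values in the local cohomology of $X$. Modulo a large prime $p$, we show that the Frobenius image of any such value comes from the Hochschild homology of $g^p$. If $g^p$ is a short word, that image is killed by a small power of a fixed function. Since $X$ has $F$-regular type, the power would have to be proportional to $p$.

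The comparison of Hochschild homology for a bimodule and for its $p$th power is due to Lipshitz--Treumann \cite{LT} and Lawson \cite{La}, following Kaledin \cite{Ka}. The lifting in Lemma~\ref{lem:lift} follows the method of Mathew \cite{Ma}. Our statements are modelled on results of Polterovich \cite{Po} on distortion in Hamiltonian groups, and of Atallah--Shelukhin \cite{AS}, who exclude Hamiltonian torsion by Smith theory. What we add is the link with local cohomology and $F$-singularities.

\section{Resolutions and kernels}

\subsection{Setup}

Varieties are integral and separated. All tensor products are derived. Complexes are indexed cohomologically, and for a spectrum $H^i$ means $\pi_{-i}$.

Let $X$ be a normal Gorenstein complex variety. A \emph{crepant resolution} of $X$ is a pair $(f\colon Y\to X,\ \mA)$ of one of two kinds.
\begin{itemize}
\item $Y$ is smooth, $f$ is proper and birational, $K_Y=f^*K_X$, and $\mA=\mO_Y$.
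\item $Y=X$, and $\mA$ is the endomorphism algebra of a nonzero reflexive sheaf, is maximal Cohen--Macaulay, and locally has finite global dimension \cite{VdB}.
\end{itemize}
In both cases $X$ has rational singularities (see \cite{SV} for the second), hence is klt. Also $Rf_*\mO_Y=\mO_X$ and $f^!\mO_X=\mO_Y$, and the trace $\tr\colon\mA\to\mO_Y$ induces an isomorphism of bimodules
\begin{equation}\label{eq:sym}
\mA\cong R\mathcal Hom_{\mO_Y}(\mA,\mO_Y).
\end{equation}
The algebra $\mA^e=\mA\boxtimes\mA^{\mathrm{op}}$ on $Y\times Y$ locally has finite global dimension, since its simple modules are external products of simple modules.

A \emph{kernel} is an object $K\in D^b(\on{coh}\mA^e)$ whose support lies in $Y\times_XY$. Kernels are locally perfect. They are closed under convolution $*$, whose unit $\Delta$ is the diagonal bimodule. For an open set $U\subset X$ we write $K|_U$ for the restriction to $f^{-1}U\times f^{-1}U$. By the support condition, restriction commutes with convolution.

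\begin{Definition}\label{def:B}
$\B$ is the group of isomorphism classes of invertible kernels $K$ such that $K|_U\cong\Delta|_U$ for some open $U\subset X$ whose complement has codimension at least two.
\end{Definition}

If $K$ is invertible, convolution with its inverse gives isomorphisms
\begin{equation}\label{eq:end}
\on{End}(K|_U)=\on{End}(\Delta|_U)=\mO_X(U)
\end{equation}
compatible with restriction. In particular $K$ is indecomposable, and an endomorphism of $K$ is determined by its restriction to any nonempty open subset of $X$.

\subsection{The obstruction}

Suppose that $X=\on{Spec}R$. For an affine open $W\subset Y$ put $B=\mA(W)$ and $M=R\Gamma(W\times W,K)$, and let
\[
\mH(W)=\HH(B,M)=B\otimes_{B^e}M .
\]
These complexes define an object $\mH\in D^b(\on{coh}Y)$. When $\mA=\mO_Y$ it is the derived restriction of $K$ to the diagonal. Set $\HH(K)=R\Gamma(Y,\mH)$, a bounded complex of $R$-modules with finitely generated cohomology. Adjunction, \eqref{eq:sym} and Grothendieck duality give
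\begin{equation}\label{eq:adj}
\Hom(K,\Delta)=\Hom_Y(\mH,\mO_Y)=\Hom_R(\HH(K),R),
\end{equation}
and likewise over open subsets of $X$. A morphism $u$ corresponds to $\HH(u)$ followed by the trace.

Now let $x_1,\dots,x_c\in R$ be a regular sequence with $c\ge2$, and put
\[
U=X\setminus V(x_1,\dots,x_c),\qquad E=H^{c-1}(U,\mO_X)=H^c_{(x)}(R).
\]
Suppose we are given an isomorphism $\alpha\colon K|_U\to\Delta|_U$. By \eqref{eq:adj} over $U$ it defines a map $\HH(K)\to R\Gamma(U,\mO_X)$, and hence
\[
\ob\colon H^{c-1}\big(\HH(K)\big)\longrightarrow E .
\]

\begin{Lemma}\label{lem:ob}
If $\ob=0$, then near each generic point $\fp$ of $X\setminus U$ the isomorphism $\alpha$ extends to a morphism $K\to\Delta$.
\end{Lemma}

\begin{proof}
There is a triangle $R\to R\Gamma(U,\mO_X)\to E[1-c]$. As $R_\fp$ is Gorenstein of dimension $c$, the module $E_\fp$ is injective. The composite $\HH(K)_\fp\to E_\fp[1-c]$ is therefore determined by $\ob$, and vanishes. So the map defined by $\alpha$ lifts to $\HH(K)_\fp\to R_\fp$. The lift spreads to a neighbourhood of $\fp$ and gives a morphism $K\to\Delta$ by \eqref{eq:adj}. It agrees with $\alpha$ generically, and so wherever both are defined, by \eqref{eq:end}.
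\end{proof}

\begin{Example}
Let $K$ be the kernel of a nontrivial spherical twist supported over a closed point $\fp$. It comes with a morphism $\Delta\to K$ which is invertible away from $\fp$. The inverse cannot extend across $\fp$, since $K$ is indecomposable and is not $\Delta$. Thus $\ob\neq0$.
\end{Example}

\section{Computing the Frobenius of the obstruction}\label{sec:frob}

This section proves the following.

\begin{Proposition}\label{prop:key}
Let $X$ be affine and $U$ as above. Let $\Gamma$ be finitely presented, let $\rho\colon\Gamma\to\B$ be a homomorphism, and let $\gamma\in\Gamma$ satisfy $|\gamma^k|=o(k^{1/3})$. Put $K=\rho(\gamma)$. Then $\ob=0$ for every isomorphism $\alpha\colon K|_U\to\Delta|_U$.
\end{Proposition}

We argue by contradiction, and fix $\eta\in H^{c-1}(\HH(K))$ with $\ob(\eta)\ne0$. Choose a finite generating set $S=S^{-1}$ of $\Gamma$ containing $\gamma$, and a finite presentation on $S$. Choose kernels $K_s$ representing $\rho(s)$, and $d\ge0$ such that they all lie in degrees $\le d$. Fix an affine open cover $\mW=\{W_1,\dots,W_m\}$ of $Y$.

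\subsection{Reduction modulo $p$}\label{sec:red}

\begin{Lemma}\label{lem:t}
There is a nonzero $t\in R$ such that:
\begin{enumerate}
\item[\textup{(i)}] $t$ kills $H^i(\HH(\Delta))$ for all $i>0$;
\item[\textup{(ii)}] for each $s\in S$, left and right multiplication by $t$ on $K_s$ are equal in the derived category, and this morphism factors through $\Delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose $t$ so that over $\{t\ne0\}$ the map $f$ is an isomorphism and every $K_s$ is isomorphic to $\Delta$. Then $\HH(\Delta)[1/t]$ is the Hochschild homology of an ordinary ring and lies in degrees $\le0$. Hence a power of $t$ satisfies (i). Clearing denominators gives morphisms $K_s\to\Delta\to K_s$ whose composite is a power of $t$ over $\{t\neq0\}$. Left and right multiplication also agree there. Both identities hold over $X$ by \eqref{eq:end}. Now replace $t$ by a large power.
\end{proof}

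Write $\ob(\eta)=[r/(x_1\cdots x_c)^j]$. Its nonvanishing means that $r\notin(x_1^j,\dots,x_c^j)$. Since $X$ is klt, we can choose a rational $\lambda\in(0,1)$ such that $(X,\lambda\on{div}t)$ is klt.

All of our data descend to a finitely generated subring $\fo\subset\C$, which we take smooth over $\Z$. The data include the locally perfect complexes $\Delta$ and $K_s$, the factorisations in Lemma~\ref{lem:t}, isomorphisms expressing the finitely many relations of $\Gamma$, the map $\alpha$, the class $\eta$ and the formula for $\ob(\eta)$. Convolution and $\HH$ commute with base change. By generic flatness we may shrink $\on{Spec}\fo$ so that the models of $X$, $Y$ and $\mA$ are flat, and the following hold over the residue field $\kappa$ of every closed point. We write $p=\on{char}\kappa$.
\begin{enumerate}
\item[(R1)] $Rf_*\mO_Y=\mO_X$, the sequence $x_1,\dots,x_c$ is regular, and $\ob(\eta)\ne0$.
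\item[(R2)] $\tr(b^p)=\tr(b)^p$ for all local sections $b$ of $\mA$.
\item[(R3)] The $K_s$ satisfy the relations of $\Gamma$, and Lemma~\ref{lem:t} holds.
\item[(R4)] For every integer $0\le a\le\lambda p$ the map $t^aF\colon E\to E$ is injective, where $F$ is the Frobenius action on $H^{c-1}(U,\mO_X)$.
\end{enumerate}
Here (R2) holds because $\mA$ is generically a matrix algebra with its usual trace.

For (R4) we use Takagi's theorem that a klt pair has strongly $F$-regular reduction at all closed points of a dense open subset of $\on{Spec}\fo$ \cite{Ta}. It provides $e\ge1$ such that the map $R\to F^e_*R$ sending $1$ to $t^b$ splits, where $b=1+\lceil\lambda(p^e-1)\rceil\ge\lambda p^e$. So $t^bF^e$ is injective on $E$. If $t^aF(\xi)=0$, then $t^{ap^{e-1}}F^e(\xi)=0$. Since $ap^{e-1}\le b$, we get $\xi=0$.

The characteristic $p$ can be taken arbitrarily large, while $c$, $d$, $m$ and $\lambda$ stay fixed. \emph{For the rest of Section~\ref{sec:frob} we work over $\kappa$}, with the same notation.

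\subsection{Topological Hochschild homology}

For a presheaf of spectra $\mathcal F$ on the affine opens of $Y$, let $\mathcal F(\mW)$ be the homotopy limit of $\mathcal F(\bigcap_{i\in I}W_i)$ over the nonempty sets $I\subset\{1,\dots,m\}$. This is a finite limit, and $\mH(\mW)=\HH(K)$. Define
\[
\mT(W)=\THH(B,M),\qquad \mH^{(p)}(W)=\HH\big(B,M^{\otimes_Bp}\big),
\]
where Hochschild homology is relative to $\kappa$. The cyclic group $C_p$ acts on $\mH^{(p)}$ by rotating the copies of $M$. There is a natural map $\mT\to\mH$.

We need one construction from homotopy theory \cite{LM,KMN}; see \cite{NS} for the Tate diagonal. For a ring $B$ and a complex of bimodules $M$ there is a map
\[
\THH(B,M)\longrightarrow\THH\big(B,M^{\otimes_Bp}\big)^{tC_p},
\]
natural in $(B,M)$, whose restriction to the $0$-simplices $M$ is induced by the Tate diagonal of $M$. Composing with the map to Hochschild homology gives
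\[
\varphi\colon\mT\longrightarrow\big(\mH^{(p)}\big)^{tC_p}.
\]
It sends the class of $b\in H^0(M)$ to the Tate class of $b\otimes\dots\otimes b$.

\begin{Lemma}\label{lem:lift}
If $p$ is large, then $\eta$ lifts to a class $\tilde\eta\in H^{c-1}(\mT(\mW))$.
\end{Lemma}

\begin{proof}
Let $\Wt$ be the ring of Witt vectors of $\kappa$. As $\fo$ is smooth over $\Z$, the map $\fo\to\kappa$ lifts to $\Wt$. Base change gives pairs $(B_\Wt,M_\Wt)$, presheaves $\mT_\Wt$ and $\mH_\Wt$, and a class $\eta_\Wt$ reducing to $\eta$. Here $\mH_\Wt$ is Hochschild homology relative to $\Wt$, so
\[
\mH_\Wt=\mT_\Wt\otimes_{\THH(\Wt)}\Wt .
\]
Let $I$ be the fibre of $\THH(\Wt)\to\Wt$. By B\"okstedt's computation \cite{Bo}, the only positive homotopy groups of $\THH(\Z)$ are $\pi_{2i-1}=\Z/i$. Since $\Wt/p$ is \'etale over $\mathbb F_p$, it follows that $I/p$ is $(2p-1)$-connective.

Each $\mT_\Wt(W)$ is $(-d)$-connective. So the $p$-completed fibre of $\mT_\Wt(W)\to\mH_\Wt(W)$ is $(2p-1-d)$-connective. The limit over $\mW$ lowers connectivity by less than $m$. For large $p$, the image of $\eta_\Wt$ in the $p$-completion of $\mH_\Wt(\mW)$ therefore lifts to the $p$-completion of $\mT_\Wt(\mW)$. The spectra $\mT(\mW)$ and $\mH(\mW)$ are $\mathbb F_p$-modules, hence $p$-complete, so this lift reduces to the required class.
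\end{proof}

\subsection{Cyclic powers}

On $Y^p$ form the tensor product of the complexes $\on{pr}_{i,i+1}^*K$ for $i\in\Z/p$, contracting adjacent factors over $\mA$. The result is a bounded $C_p$-equivariant complex $\mK$ with $R\Gamma(W^p,\mK)=\mH^{(p)}(W)$. Put
\[
P=R\Gamma(Y^p,\mK).
\]
This is a bounded complex of modules over $R^{\otimes p}\rtimes C_p$. Pushing forward to the first factor shows that
\begin{equation}\label{eq:P}
P\cong\HH(K^{*p})
\end{equation}
as complexes of $R$-modules, where $R$ acts through the first factor of $R^{\otimes p}$.

\begin{Lemma}\label{lem:loc}
Restriction induces an equivalence $P^{tC_p}\simeq(\mH^{(p)})^{tC_p}(\mW)$.
\end{Lemma}

\begin{proof}
Let $\Omega=\bigcup_iW_i^p$. Then $\mH^{(p)}(\mW)=R\Gamma(\Omega,\mK)$, and the Tate construction commutes with finite limits. So we must show that the fibre $Q$ of $P\to R\Gamma(\Omega,\mK)$ has $Q^{tC_p}=0$.

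The set $\Omega$ contains the diagonal $Y\subset Y^p$. Hence $Q=R\Gamma(Y^p\setminus Y,\mathcal G)$, where $\mathcal G$ is the local cohomology of $\mK$ along $Y^p\setminus\Omega$. This is a bounded equivariant quasi-coherent complex. Since $C_p$ acts freely on $Y^p\setminus Y$, it descends to the quotient, a separated algebraic space of finite type. The cohomology of the descended complex is $Q^{hC_p}$, which is therefore bounded. As $Q$ is bounded, the cohomology of $Q^{tC_p}$ agrees with that of $Q^{hC_p}$ in high degrees. It is also periodic, so it vanishes.
\end{proof}

For an affine open $W\subset f^{-1}U$ the map $\alpha$ identifies $M$ with $B$. So $\mT(W)$, $\mH(W)$ and $\mH^{(p)}(W)$ are connective, and there are maps
\[
\tau_1\colon\mH(W)\to\mO_Y(W),\qquad \tau_p\colon\mH^{(p)}(W)\to\mO_Y(W)
\]
given on $H^0$ by $b\mapsto\tr(b)$ and $b_1\otimes\dots\otimes b_p\mapsto\tr(b_1\cdots b_p)$. The second is linear over $R^{\otimes p}\rtimes C_p$, where $C_p$ acts trivially on the target and $R^{\otimes p}$ acts through multiplication $R^{\otimes p}\to R$.

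Let $\mW'$ be the cover of $f^{-1}U$ by the affine opens $W_i\cap\{x_j\ne0\}$. Then $\mO_Y(\mW')=R\Gamma(U,\mO_X)$, which maps to its top cohomology $E[1-c]$. In this way $\tau_1$ induces $\ob$, and $\tau_p$ induces a morphism
\[
\beta\colon P\longrightarrow\mH^{(p)}(\mW')\longrightarrow E[1-c]\qquad\text{in }D\big(R^{\otimes p}\rtimes C_p\big).
\]
Multiplication by $R$ on $E$ commutes with the action of $R^{\otimes p}\rtimes C_p$, so it makes sense to multiply $\beta$ by an element of $R$.

\begin{Proposition}\label{prop:frob}
Suppose that $p$ is large. If $t^a\beta=0$, then $t^aF(\ob(\eta))=0$.
\end{Proposition}

\begin{proof}
For a bounded complex $L$ of $\kappa$-vector spaces with trivial action we have $L^{tC_p}=L\otimes_\kappa\kappa^{tC_p}$. A $\kappa$-linear retraction $\kappa^{tC_p}\to\kappa$ therefore gives a map $\pi\colon L^{tC_p}\to L$, natural in $L$.

On the affine opens of $f^{-1}U$ consider the two maps of presheaves
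\[
\mT\xrightarrow{\ \varphi\ }\big(\mH^{(p)}\big)^{tC_p}\xrightarrow{\ \tau_p\ }\mO_Y^{tC_p}\xrightarrow{\ \pi\ }\mO_Y,
\qquad
\mT\longrightarrow\mH\xrightarrow{\ \tau_1\ }\mO_Y\xrightarrow{\ F\ }\mO_Y .
\]
The source is connective and the target is discrete, so each is determined by its effect on $\pi_0$. They send the class of $b\in B$ to $\tr(b^p)$ and $\tr(b)^p$ respectively. By (R2) they agree.

By Lemmas~\ref{lem:lift} and~\ref{lem:loc} we may regard $\varphi(\tilde\eta)$ as a class in $H^{c-1}(P^{tC_p})$. Restricting $\tilde\eta$ to $\mW'$ and using the identity just proved, we find
\[
\pi\big(\beta^{tC_p}(\varphi(\tilde\eta))\big)=F(\ob(\eta)).
\]
Since $\pi$ commutes with multiplication by $t^a$ on $E$, the result follows.
\end{proof}

\subsection{Counting poles}

\begin{Lemma}\label{lem:count}
Let $\ell=|\gamma^p|$. Then $t^a\beta=0$ for $a=(d+m)^2(\ell+1)^3$.
\end{Lemma}

\begin{proof}
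By (R3), $K^{*p}$ is isomorphic to a convolution of $\ell$ of the kernels $K_s$. Tensor products are right exact, and pushforward along $Y$ has cohomological dimension less than $m$. So \eqref{eq:P} shows that
\[
H^i(P)=0\quad\text{for }i>L:=(d+m)(\ell+1).
\]
Convolve the factorisations in Lemma~\ref{lem:t}(ii). Since left and right multiplication by $t$ agree on each factor, we find that multiplication by $t^\ell$ on $K^{*p}$ factors through $\Delta$. By Lemma~\ref{lem:t}(i), the element $t^{\ell+1}\otimes1\otimes\dots\otimes1$ kills $H^i(P)$ for every $i>0$.

These isomorphisms and factorisations need not respect the action of $C_p$, so we use only the two conclusions about $H^i(P)$. The class $\beta$ lies in the $R$-module $\Hom_{D(R^{\otimes p}\rtimes C_p)}(P,E[1-c])$. The truncations of $P$ and the Hochschild--Serre spectral sequence give this module a finite filtration by $R$-submodules. Its factors are subquotients of
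\[
H^u\Big(C_p,\ \on{Ext}^v_{R^{\otimes p}}\big(H^i(P),E\big)\Big),\qquad u,v\ge0,\quad u+v=i+1-c .
\]
As $c\ge2$, a nonzero term has $1\le i\le L$ and $0\le u<i$. So there are at most $L^2$ of them. The action of $t$ on the Ext group through $E$ is the action of $t\otimes1\otimes\dots\otimes1$, so each term is killed by $t^{\ell+1}$. Hence $t^{(\ell+1)L^2}\beta=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Since $|\gamma^p|=o(p^{1/3})$, the integer $a$ of Lemma~\ref{lem:count} is at most $\lambda p$ for large $p$. Proposition~\ref{prop:frob} gives $t^aF(\ob(\eta))=0$. Then $\ob(\eta)=0$ by (R4), contradicting (R1).
\end{proof}

\section{Subgroups of the autoequivalence group}

\subsection{No torsion}

We return to characteristic zero, and $X$ need not be affine.

\begin{Theorem}\label{thm:main}
Let $\Gamma$ be finitely presented, let $\rho\colon\Gamma\to\B$ be a homomorphism, and let $\gamma\in\Gamma$ satisfy $|\gamma^k|=o(k^{1/3})$. Then $\rho(\gamma)=1$. In particular, $\B$ is torsion-free.
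\end{Theorem}

\begin{proof}
Put $K=\rho(\gamma)$, and choose an isomorphism $\alpha$ from $K$ to $\Delta$ outside a closed subset of codimension at least two. Let $U$ be the union of the open subsets of $X$ over which $\alpha$ extends to an isomorphism. These extensions are unique by \eqref{eq:end}, and $K|_U$ is a sheaf, so they glue. We must show that $U=X$.

Otherwise let $\fp$ be a generic point of $X\setminus U$. It has codimension $c\ge2$. Replace $X$ by an affine neighbourhood of $\fp$ on which $X\setminus U$ is cut out, as a set, by a regular sequence of length $c$. Proposition~\ref{prop:key} applies to both $\gamma$ and $\gamma^{-1}$. By Lemma~\ref{lem:ob}, after shrinking again around $\fp$ there are morphisms
\[
u\colon K\to\Delta,\qquad u'\colon K^{-1}\to\Delta
\]
that are isomorphisms over $U$, with $u$ extending $\alpha$. The composite
\[
\Delta\cong K*K^{-1}\xrightarrow{\ K*u'\ }K\xrightarrow{\ u\ }\Delta
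\]
is multiplication by a function that is invertible on $U$. As $c\geq2$, this function is a unit. So $u$ is a split epimorphism. Since $K$ is indecomposable, $u$ is an isomorphism, contradicting $\fp\notin U$.

For the last assertion take $\Gamma$ to be finite cyclic.
\end{proof}

\begin{Corollary}
\begin{enumerate}
\item[\textup{(i)}] If $g,h\in\B$ satisfy $ghg^{-1}=h^q$ with $|q|\ge2$, then $h=1$.
\item[\textup{(ii)}] If $\Gamma$ has finite index in $\on{SL}_r(\Z)$ with $r\ge3$, then every homomorphism $\Gamma\to\B$ is trivial.
\end{enumerate}
\end{Corollary}

\begin{proof}
(i) In the group $\langle g,h\mid ghg^{-1}=h^q\rangle$ we have $|h^k|=O(\log k)$.

(ii) The group $\Gamma$ is finitely presented and contains an element $\gamma$ of infinite order with $|\gamma^k|=O(\log k)$ \cite{LMR}. So the kernel is infinite. By Margulis's normal subgroup theorem it has finite index. The image is then a finite subgroup of $\B$, and so is trivial.
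\end{proof}

\subsection{Quotient singularities}

Let $G\subset\on{SL}_n(\C)$ be finite, $X=\A^n/G$ and $\Lambda=\C[x_1,\dots,x_n]\rtimes G$. Then $\Lambda$ is a noncommutative crepant resolution of $X$ \cite{VdB}. By $\Aut D^b_G(\A^n)$ we mean the group of Fourier--Mukai autoequivalences, that is, of two-sided tilting complexes of $\Lambda$ over $\C$.

\begin{Corollary}\label{cor:quot}
There is a decomposition
\[
\Aut D^b_G(\A^n)=\B\rtimes\Big(\Z\times\big(G^\vee\rtimes\Aut X\big)\Big)
\]
with $\B$ torsion-free. If $G$ fixes no nonzero vector, then the finite subgroups of $\Aut D^b_G(\A^n)$ are, up to isomorphism, exactly those of $G^\vee\rtimes(N/G)$.
\end{Corollary}

\begin{proof}
A two-sided tilting complex induces an automorphism of the centre of $\Lambda$, and is supported on the graph of the resulting automorphism of $X$. Over the smooth locus $X_{\mathrm{reg}}$, taking invariants is a Morita equivalence between $\Lambda$ and the structure sheaf. A two-sided tilting complex between commutative domains is a shifted invertible module, twisted by an isomorphism \cite{Ye}. So over $X_{\mathrm{reg}}$ our complex is a shifted line bundle on the graph. This defines a homomorphism
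\begin{equation}\label{eq:res}
\Aut D^b_G(\A^n)\longrightarrow\Z\times\big(\on{Cl}(X)\rtimes\Aut X\big)
\end{equation}
with kernel $\B$, and $\on{Cl}(X)=G^\vee$.

The free locus of $G$ in $\A^n$ is the universal cover of $X_{\mathrm{reg}}$, and its complement has codimension at least two. Hence each automorphism of $X$ lifts to an automorphism of $\A^n$ normalising $G$, uniquely up to $G$. These lifts, the characters of $G$ and the shift split \eqref{eq:res}.

By Theorem~\ref{thm:main}, a finite subgroup embeds in $G^\vee\rtimes\Aut X$. If $G$ fixes no nonzero vector, then the lifts fix the origin. Their derivatives define a retraction $\Aut X\to N/G$ compatible with the action on $G^\vee$. It is injective on finite subgroups, because a finite group of automorphisms of $\A^n$ fixing the origin acts faithfully on the tangent space there. Conversely, $G^\vee\rtimes(N/G)$ is a subgroup of $\Aut D^b_G(\A^n)$ by the splitting.
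\end{proof}

\subsection{Projective varieties}

\begin{Corollary}\label{cor:proj}
Let $Y$ be smooth and projective, with $K_Y$ or $-K_Y$ nef and big, and let $f\colon Y\to X$ be the associated contraction. There is a homomorphism
\[
\Aut D^b(Y)\longrightarrow\Z\times\big(\on{Cl}(X)\rtimes\Aut X\big)
\]
with torsion-free kernel. If $K_Y$ is nef and big and $H^1(Y,\mO_Y)=0$, then $\Aut D^b(Y)$ is virtually torsion-free.
\end{Corollary}

\begin{proof}
By the basepoint-free theorem $\omega_Y$ is pulled back from a line bundle on $X$, so $X$ is Gorenstein and $f$ is crepant. An autoequivalence has a Fourier--Mukai kernel \cite{Or}. It commutes with the Serre functor, and so induces an automorphism $s\mapsto s'$ of the canonical or anticanonical ring. The sections $\on{pr}_1^*s$ and $\on{pr}_2^*s'$ act in the same way on the kernel. Hence the kernel is supported over the graph of the induced automorphism of $X$; see \cite{To}. Since $f$ is an isomorphism over $X_{\mathrm{reg}}$, the construction of \eqref{eq:res} applies, and the kernel of the homomorphism is $\B$.

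Under the last hypotheses $\Aut X$ is finite and $\on{Cl}(X)$ is finitely generated, so the target is virtually torsion-free.
\end{proof}

\section{Future directions}

The method gives no generators for $\B$, and it does not construct the conjectural McKay equivalence for crepant resolutions in dimension four or more. It suggests three questions.
\begin{itemize}
\item Is every cyclic subgroup undistorted in every finitely generated subgroup of $\B$? The exponent $1/3$ comes only from the count in Lemma~\ref{lem:count}.
\item What are the conjugacy classes of the finite subgroups in Corollary~\ref{cor:quot}?
\item For $G\subset\on{SL}_3(\C)$, is every element of $\B$ a composite of wall-crossing equivalences and twists by line bundles?
\end{itemize}

\end{document}
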